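\documentclass[a4paper,oneside,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\Bur}{\mathcal B}
\newcommand{\cc}{\mathfrak c}
\newcommand{\El}{\mathrm{El}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\sm}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\newcommand{\mat}[1]{\begin{pmatrix}#1\end{pmatrix}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
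\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\title[Flow equivalence of $G$-sofic shifts]{Flow equivalence of sofic shifts\\ with finite group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify sofic shifts with a shift-commuting action of a finite group $G$ up to equivariant flow equivalence. The action need not be free, and the shift need not be irreducible or of finite type. The criterion is an equivalence of matrices $1-A$ over a ring of finite rank over $\Z$, subject to conditions in $K_1$ of integral group rings and to orientation conditions. We show that this criterion is decidable. In particular, flow equivalence of sofic shifts is decidable, and so is equivariant flow equivalence of the free $G$-SFTs classified by Boyle, Carlsen and Eilers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
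\tableofcontents

\section{Introduction}

The sofic shifts are the subshifts described by finite automata; they include the shifts of finite type (SFTs). Throughout, $G$ is a finite group, and a \emph{$G$-sofic shift} is a nonempty sofic shift with a continuous $G$-action commuting with the shift. Nothing else is assumed about the action.

We will classify all $G$-sofic shifts up to equivariant flow equivalence (Theorem \ref{classification}) and prove that this relation is decidable (Theorem \ref{decidable}).

For SFTs without a group, the classification is due to Franks \cite{Franks} in the irreducible case and to Huang in general \cite{Boyle,BH}. Boyle and Sullivan \cite{BSu} treated free actions on irreducible SFTs. Boyle, Carlsen and Eilers \cite[Theorems 5.1 and 5.3]{BCE} treated free actions on all SFTs, in terms of stable elementary equivalence of blocked matrices over $\Z G$. They asked for a matrix framework for nonfree actions \cite[Problem 2.2]{BCE} and for a decision procedure \cite[Section 5]{BCE}. Boyle and Steinberg \cite{BSt} gave such a procedure for SFTs with $G$ trivial. Our results remove both the freeness and the finite type hypotheses from the classification in \cite{BCE}, bound the stabilization needed, and supply the decision procedure.

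Even for trivial $G$, less was known about sofic shifts. Complete invariants were available for special classes, notably the irreducible shifts of point extension type \cite{BCEsofic}. Costa and Steinberg \cite{CS} proved that the Karoubi envelope of the syntactic semigroup, with its action on the Krieger cover, is a flow invariant. It is not complete. Shift equivalence of sofic shifts has an algebraic theory \cite{BK} and is decidable \cite{KR}, and it was suggested in \cite{BCEsofic} that a similar framework should suit flow equivalence.

Our invariant has two layers. The first is a finite category, which records how each path acts on the Krieger cover and which subgroup of $G$ fixes it. This generalizes both the coset structures of \cite{BCE} and the invariant of \cite{CS}. The second is the matrix $1-A$ over a linearization of that category.

As in \cite{Boyle,BSu,BCE}, the main work is a Factorization Theorem, which realizes algebraic equivalences by moves on graphs. Our matrices have no block triangular form to induct on, so we induct on the principal ideals of the category. There are three kinds of inductive step. One is a computation in a cyclic group ring, and one is a token game. In the third, we adjoin a vertex orbit with exactly two loops, which lets matrices with negative entries appear as Schur complements of positive ones. The earlier factorization theorems are not used.

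The sections are arranged as follows. Section \ref{background} fixes the algebraic background, and Section \ref{structures} sets up the presentations and their invariants. The main results are stated in Section \ref{main}. Section \ref{necessity} proves that the algebraic condition is necessary. The Factorization Theorem is stated in Section \ref{setting} and proved in Section \ref{factorproof}. Section \ref{conclusion} completes the classification and gives the algorithm. Two auxiliary results are proved in the appendices.

\section{Background}\label{background}

We use \cite{LM} for symbolic dynamics and \cite{Bass} for $K_1$. Arrows and matrices are composed from left to right, and $1$ denotes an identity matrix.

\subsection{Flow equivalence}
The action on a $G$-sofic shift extends to its mapping torus. A \emph{$G$-flow equivalence} is an equivariant homeomorphism of mapping tori which takes flow orbits to flow orbits and preserves their direction. A $G$-sofic shift is $G$-flow equivalent to its return map on any $G$-invariant clopen set which meets every forward orbit. For cross sections, see \cite{BCEisotopy}.

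\subsection{Equivalences and torsion}
We call the morphisms of an additive category \emph{matrices}. Let $M,M'$ be endomorphisms of objects $V,V'$, regarded as two-term complexes. A \emph{map} $f\colon M\to M'$ is a pair $(f_1,f_0)$ of matrices $V\to V'$ with $Mf_0=f_1M'$. Two maps are \emph{homotopic} if their difference has the form $(Mh,hM')$. An \emph{equivalence} is a map which is invertible up to homotopy.

Inclusion and projection are mutually inverse equivalences between $M$ and a \emph{stabilization} $M\oplus 1_Q$. So the upper left corner of an isomorphism $F\colon M\oplus1_Q\to M'\oplus1_{Q'}$ is an equivalence $M\to M'$. We say that $F$ \emph{represents} every map homotopic to this corner.

The group $K_1$ of the category is generated by conjugacy classes $[u]$ of automorphisms, with $[uu']=[u]+[u']$ and $[u\oplus1]=[u]$. Block unitriangular matrices have class zero. The identity
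\begin{equation}\label{rotate}
\sm{1&-a\\0&1}\sm{1+ab&0\\0&1}\sm{1&0\\b&1}
=\sm{1&0\\b&1}\sm{1&0\\0&1+ba}\sm{1&-a\\0&1}
\end{equation}
shows that if $1+ab$ is invertible, then so is $1+ba$, and $[1+ab]=[1+ba]$.

The next lemma is a form of Fitting's argument on presentations of modules.

\begin{lemma}\label{represent}
Let $f\colon M\to M'$ be an equivalence, and suppose that $\Psi=\sm{f_0&a\\b&d}\colon V\oplus Q\to V'\oplus Q'$ is invertible. Then $f$ is the corner of an isomorphism $F\colon M\oplus1_Q\to M'\oplus1_{Q'}$ with $F_0=\sm{1&0\\c&1}\Psi$ for some $c$. In particular, every equivalence is represented by an isomorphism $M\oplus1_{V'}\to M'\oplus1_V$.
\end{lemma}

\begin{proof}
Let $g$ be a homotopy inverse, with $1-g_0f_0=hM'$. Take $c=-bg_0$ and
\[
F_0=\mat{f_0&a\\bhM'&d+ca},\qquad F_1=\mat{f_1&Ma\\bh&d+ca}.
\]
Then $F$ is a map with corner $f$, so it is an equivalence and its mapping cone is contractible. Cancelling the isomorphism $F_0$ from the cone leaves the two-term complex $F_1$. Hence $F_1$ is invertible. For the last claim use $\Psi=\sm{f_0&1\\1&0}$.
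\end{proof}

The \emph{torsion} of $f$ is $\tau(f)=[F_1^{-1}F_0]$, where $F$ represents $f$. This expression is unchanged by stabilization and additive under composition. To see that it is well defined, it therefore suffices to consider an $F$ representing the identity. After stabilizing by $V$ we may identify $Q$ with $Q'$. Then $F=(1+\widetilde Mh,\,1+h\widetilde M)$ with $\widetilde M=M\oplus 1_Q$, and $[F_1]=[F_0]$ by \eqref{rotate}.

\subsection{The Burnside category}
For a finite group $W$, the objects of $\Bur_W$ are the finite $W$-sets. Its morphisms are the formal differences of isomorphism classes of spans $V\leftarrow E\to V'$ of finite $W$-sets. Spans are added by disjoint union and composed by fiber product. The free $W$-sets form a full subcategory equivalent to the finitely generated free $\Z W$-modules. We prove the following in Appendix \ref{kappendix}.

\begin{proposition}\label{retraction}
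The map $K_1(\Z W)\to K_1(\Bur_W)$ has an explicit left inverse $\rho_W$. From an automorphism $u$ one can compute an invertible matrix over $\Z W$ of class $\rho_W[u]$.
\end{proposition}

\section{Transition structures}\label{structures}

\subsection{Spans and automata}
A \emph{vertex set} is a finite $G$-set $V$ together with a $G$-map from a finite $G$-set $S$ onto $V$. The fiber $S_v$ is the set of \emph{states} at $v$, and $G_v$ is the stabilizer of $v$.

An \emph{arrow} $\xi\colon v\to w$ is a pair $(L,\varphi)$, where $L\le G_v\cap G_w$ and $\varphi$ is a nonempty $L$-equivariant partial map from $S_v$ to $S_w$. We call $L$ the \emph{group} of $\xi$. Consecutive arrows are multiplied by
\[
(L,\varphi)(L',\varphi')=(L\cap L',\varphi\varphi').
\]
The product is $0$ if $\varphi\varphi'$ is empty or the arrows are not consecutive. The identity at $v$ is $1_v=(G_v,\mathrm{id})$. The group $G$ acts on arrows by transport of structure, and an arrow is fixed by its group.

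The \emph{size} of $\xi$ is $|\xi|=|L|\,|\im\varphi|$, and $|v|=|1_v|$. A product is no larger than either factor. An arrow $\xi\colon v\to w$ is invertible if and only if $|v|=|\xi|=|w|$. If $\xi\colon v\to gv$ is invertible, then by finiteness
\begin{equation}\label{order}
\xi\,(g\xi)\cdots(g^{m-1}\xi)=1_v\quad\text{for some $m\ge1$ with $g^m=1$.}
\end{equation}

A \emph{span} $V\to V'$ is a finite $G$-set $E$ with a $G$-map $e\mapsto[e]$ to the arrows from $V$ to $V'$, such that the group of $[e]$ is $G_e$. Spans are taken up to isomorphism and added by disjoint union. The product $EE'$ is the set of pairs $(e,e')$ with $[e][e']\ne0$.

The transitive spans are called \emph{basic}. They correspond to $G$-orbits of arrows, and we write $\spn\xi$ for the one containing $\xi$. Every span is uniquely a sum of basic spans. The basic spans occurring in $\spn\xi\spn\eta$ are the nonzero $\spn{\xi(g\eta)}$, $g\in G$. If $\xi$ ends at $w$, $\eta$ starts at $w$, and one of them has group $G_w$, then $\spn\xi\spn\eta=\spn{\xi\eta}$.

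An \emph{automaton} on $V$ is a span $A\colon V\to V$. Its elements are the edges of a graph on $V$. The \emph{value} of a path $e_1\cdots e_m$ is $[e_1]\cdots[e_m]$; the empty path at $v$ has value $1_v$. The bi-infinite paths whose finite subpaths all have nonzero value form a sofic shift $X_A$ with a $G$-action.

\subsection{Canonical automata}
Let $\Gamma$ be a finite graph on which $G$ acts. Let $Y$ be a $G$-invariant sofic subshift of its edge shift, using every vertex and edge. The \emph{follower set} of a left-infinite ray of $Y$ is the set of right-infinite rays which can follow it in $Y$. Let $S_v$ be the finite set of follower sets of rays ending at $v$. An edge $e$ defines the partial map $P\mapsto\{z:ez\in P\}$, defined where this set is nonempty. This is Krieger's construction \cite{Krieger}, carried out over $\Gamma$.

It gives an automaton $A$ in which a path has nonzero value exactly when it occurs in $Y$. Thus $X_A=Y$. We call such automata \emph{canonical}. Every $G$-sofic shift has a canonical presentation on one vertex: join a generating clopen partition with its $G$-translates, and use the atoms as edges.

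\subsection{Transition structures}
\begin{definition}
A \emph{transition structure} on a vertex set $\Omega$ is a $G$-invariant set $\T$ of arrows which contains the identities and is closed under nonzero products. The additive category $\Z\T$ has as objects the finite formal sums of $G$-orbits in $\Omega$. The morphisms between two orbits form the free abelian group on the basic spans $\spn\xi$ between them with $\xi\in\T$.
\end{definition}

The nonzero values of paths in an automaton $A$ on $V$ form a transition structure $\T_A$. We say that $A$ is \emph{embedded} in $\T$ if $V\subset\Omega$ and the restriction of $\T$ to $V$ is $\T_A$. Then $1-A$ is a matrix over $\Z\T$. An arrow $\chi\colon v\to w$ of $\T$ is a \emph{section} if $\chi\chi^*=1_v$ for some $\chi^*\in\T$. In that case $v$ is a \emph{retract} of $w$.

\subsection{Moves}
A \emph{loop} at $v$ is an edge from $v$ to a vertex of $Gv$ whose value is invertible. An automaton is \emph{reduced} if every vertex has a loop. We use the following moves $A\to\widehat A$, and their inverses. Each induces an equivalence $1-A\to1-\widehat A$.

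If $A=\sm{A_0&a\\b&0}$ on $V_0\sqcup V_1$, then \emph{elimination} of $V_1$ gives $\widehat A=A_0+ab$ on $V_0$. The inverse move is \emph{insertion}. We have
\[
1-A=\sm{1&-a\\0&1}\bigl((1-\widehat A)\oplus1\bigr)\sm{1&0\\-b&1},
\]
so elimination and insertion induce, respectively,
\begin{equation}\label{elimmaps}
\Bigl(\sm{1\\0},\sm{1\\b}\Bigr)\qquad\text{and}\qquad\bigl((1\ \ a),\,(1\ \ 0)\bigr).
\end{equation}
One kind of insertion is \emph{subdivision} of an invariant set of edges. An edge with value $(L,\varphi)$ is factored, as $\varphi$ followed by an inclusion, through a new vertex with stabilizer $L$ and state set $\im\varphi$. The new vertex has the size of the edge.

Next let $n$ be an orbit of edges joining two different vertex orbits. If its terminal vertices have loops, the \emph{row cut} of $n$ gives $\widehat A=A-n+nA$. Then $1-\widehat A=(1+n)(1-A)$, and the induced equivalence is $(1-n,1)$. If its initial vertices have loops, the \emph{column cut} gives $\widehat A=A-n+An$ and induces $(1,1+n)$. Cuts are adapted from \cite{Boyle,BSu,BCE}.

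A \emph{chain} is a finite sequence of moves. Inserted vertices are always given new names.

\begin{lemma}\label{moves}
A move $A\to\widehat A$ preserves the $G$-flow equivalence class of $X_A$. If $A$ is embedded in a structure $\T$ on $\Omega$, then $\widehat A$ is embedded in a structure whose restriction to $\Omega$ is $\T$.
\end{lemma}

\begin{proof}
Elimination presents the return map to the set where $x_0$ starts in $V_0$. Row and column cuts present the return maps to $\{x_{-1}\notin n\}$ and $\{x_0\notin n\}$.

Elimination does not change the values of paths between the remaining vertices. After a row cut, each new edge has the value of an old path. Conversely, by \eqref{order}, a removed edge $e$ has the value of a new path $(e\ell_1)\ell_2\cdots\ell_m$, where the $\ell_i$ are loops. So $\T_{\widehat A}=\T_A$, and likewise for column cuts.

For an insertion, take the structure generated by $\T$ and the edge values of $\widehat A$. A nonzero product of generators passes through a new vertex by two edges whose product is in $\T_A$. So the restriction to $\Omega$ is $\T$. In a product joining vertices of $\widehat A$, each maximal run of generators from $\T$ joins vertices of $A$, and so has its value in $\T_A\subset\T_{\widehat A}$.
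\end{proof}

We enlarge $\T$ in this way without further mention. A chain then induces an equivalence over $\Z\T$.

\begin{proposition}\label{reduce}
From any automaton $A$ one can compute a chain to a reduced automaton. It retains the vertices with loops and the edges between them. Every vertex it inserts is smaller than some loopless vertex of $A$. If $A$ is canonical, so is the result.
\end{proposition}

\begin{proof}
If $v$ has no loop, the edges from $Gv$ to $Gv$ have size less than $|v|$. Subdivide them and eliminate $Gv$. This replaces one loopless orbit by finitely many of smaller size, so the process terminates.

Elimination identifies the rays, and hence the follower sets, at the remaining vertices. At the midpoint of a subdivided edge $e$, the follower sets correspond to those of rays ending in $e$, and these form the image of the partial map of $e$. So both operations preserve canonical automata.
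\end{proof}

\subsection{Classes}
For $\xi,\eta\in\T$, write $\xi\preceq\eta$ if $\xi=\alpha(g\eta)\beta$ for some $\alpha,\beta\in\T$ and $g\in G$. This implies $|\xi|\le|\eta|$. The equivalence classes of this preorder are the \emph{classes} of $\T$. A class is \emph{regular} if it contains an idempotent, and \emph{null} otherwise.

Since $G$ is finite, distinct translates of a Green $\mathcal J$-class of the finite semigroup $\T\cup\{0\}$ are incomparable. So our classes are the $G$-orbits of nonzero $\mathcal J$-classes. Two standard facts \cite[Appendix A]{RS} carry over:
\begin{itemize}
\item the class of $\xi$ is regular if and only if $\xi=\xi\chi\xi$ for some $\chi\in\T$;
\item a null class contains no product of two of its members.
\end{itemize}
The preorder and regularity are unaffected when $\T$ is extended to more vertices with the same restriction to $\Omega$.

A vertex $y$ has \emph{type} $\cc$ if $1_y\in\cc$. If $y,y'$ have the same type, then $y$ is a retract of a translate of $y'$, and by size it is isomorphic in $\T$ to that translate.

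We may assume that every regular class $\cc$ is the type of a vertex. Indeed, take an idempotent $\varepsilon\in\cc$ and factor it as $\alpha\beta$ through a new vertex $y$, as in subdivision. Then $\beta\alpha=1_y$, and adjoining $Gy$ and the translates of $\alpha,\beta$ creates no arrows between old vertices.

\subsection{The graph of a regular class}\label{phi}
Fix $y$ of type $\cc$. The invertible basic spans $Gy\to Gy$ in $\T$ form a finite group $W=W_\cc$.

For a sum $V$ of orbits, let $\Phi_\cc(V)$ be the set of $G$-orbits of sections from $Gy$ to $V$. For a span $E\colon V\to V'$, let $\Phi_\cc(E)$ be the set of $G$-orbits of pairs $(\chi,e)$, where $\chi\in\T$ starts in $Gy$, $e\in E$, and $\chi[e]$ is a section. An initial factor of a section is a section. Hence the maps to $\chi$ and $\chi[e]$ give a span from $\Phi_\cc(V)$ to $\Phi_\cc(V')$, and products of spans are preserved. With $W$ acting by precomposition, we obtain an additive functor
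\[
\Phi_\cc\colon\Z\T\to\Bur_W .
\]
It is an equivariant form of the Sch\"utzenberger representation, and up to isomorphism it does not depend on $y$. It has the following properties.
\begin{enumerate}
\item If $\Phi_\cc\spn\xi\neq0$, then $1_y\preceq\xi$.
\item $\Phi_\cc(Gy)$ is the free orbit $W$, and $\Phi_\cc$ maps $\Z W\subset\End(Gy)$ isomorphically onto its endomorphism ring.
\item If $A$ is embedded in $\T$, the graph $\Phi_\cc(A)$ is empty or strongly connected.
\end{enumerate}
The first is immediate. The second holds because sections between vertices of equal size are invertible. For the third, let $\chi,\chi'$ be sections from $y$. Then $\chi^*\chi'$ is the value of a path in $A$, which lifts to a path from $\chi$ to $\chi'$.

For an automorphism $U$ and an equivalence $f$ over $\Z\T$, put
\[
\kappa_\cc(U)=\rho_W[\Phi_\cc U],\qquad \tau_\cc(f)=\rho_W\bigl(\tau(\Phi_\cc f)\bigr)\qquad\text{in }K_1(\Z W_\cc).
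\]

Suppose that $\Phi_\cc(A)$ is a \emph{cycle}, meaning a single directed cycle. Forget the $W$-action and let the integer matrix $1-\Phi_\cc(A)$ act on row vectors. Its kernel is infinite cyclic, generated by the sum of the vertices. Its cokernel is infinite cyclic, generated by the common class of the vertices. If $\Phi_\cc(A')$ is also a cycle, an equivalence $1-A\to1-A'$ is \emph{oriented at $\cc$} if it preserves both generators. The same term applies to an isomorphism representing it.

\begin{example}
Suppose that $G$ acts freely on $V$ and each vertex has one state. After base points are chosen, spans are matrices over $\Z_+G$. The structure $\T_A$ records the sets of weights of paths, as the coset structures of \cite{BCE} do. For reduced $A$, the regular classes correspond to the irreducible components of that matrix, the $W_\cc$ are their weights groups, and $\Phi_\cc(A)$ is a cycle for the cycle components.
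\end{example}

\begin{example}
Let $G=\Z/2$ act on the full $3$-shift by exchanging two symbols. On one vertex, the endomorphism ring is the Burnside ring $\Z[t]/(t^2-2t)$, and $A=1+t$. The class of $1$ has trivial group $W$, and its graph is a cycle. The class of $t$ has $W=\Z/2$, and its graph presents the $3$-shift.
\end{example}

\begin{example}
The even shift, with $G$ trivial, has a reduced canonical automaton with one vertex and three states. One edge exchanges two states and fixes the third; the other has rank one. The invertible arrows form a class with $W=\Z/2$, whose graph is a $2$-cycle. The arrows of rank one form a class with $W$ trivial, whose graph is that of the Fischer cover.
\end{example}

\section{The main results}\label{main}

Let $A$ and $A'$ be reduced automata on $V$ and $V'$.

\begin{definition}
A \emph{matching} of $A$ and $A'$ is a transition structure $\T$ on $V\sqcup V'$ in which both are embedded, and in which every vertex of either is a retract of a vertex of the other.
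\end{definition}

There are only finitely many matchings. For trivial $G$, a matching expresses an equivalence of Karoubi envelopes compatible with their actions on states, as in \cite{CS}.

\begin{definition}\label{admissible}
An equivalence $f\colon1-A\to1-A'$ is \emph{admissible at} a regular class $\cc$ if one of the following holds:
\begin{enumerate}
\item[(a)] $\Phi_\cc(A)$ and $\Phi_\cc(A')$ are both cycles, and $f$ is oriented at $\cc$;
\item[(b)] neither is a cycle, and $\tau_\cc(f)=0$.
\end{enumerate}
It is \emph{admissible} if it is admissible at every regular class of the matching.
\end{definition}

By Proposition \ref{reduce}, every $G$-sofic shift has a reduced canonical presentation. So the next theorem applies to all of them.

\begin{theorem}\label{classification}
Let $G$ be a finite group, and let $A,A'$ be reduced canonical automata on $V,V'$. The following are equivalent.
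\begin{enumerate}
\item $X_A$ and $X_{A'}$ are $G$-flow equivalent.
\item For some matching $\T$, there is an admissible equivalence $1-A\to1-A'$ over $\Z\T$.
\item For some matching $\T$, there are units $U_1,U_0$ of the ring $\Lambda=\End_{\Z\T}(V\oplus V')$ with
\[
\mat{1-A&0\\0&1}U_0=U_1\mat{1&0\\0&1-A'},
\]
such that for each regular class $\cc$, either $\Phi_\cc(A)$ and $\Phi_\cc(A')$ are both cycles and $(U_1,U_0)$ is oriented at $\cc$, or neither is a cycle and $\kappa_\cc(U_0)=\kappa_\cc(U_1)$.
\end{enumerate}
\end{theorem}

The ring $\Lambda$ is free of finite rank over $\Z$. Condition (3) involves matrices of one specified size, whereas the criterion of \cite{BCE} quantifies over all stabilizations.

\begin{theorem}\label{decidable}
There is an algorithm which decides, given a finite group $G$ and two $G$-sofic shifts, whether they are $G$-flow equivalent. The shifts are given by labeled graphs and the actions by block codes.
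\end{theorem}

\begin{corollary}
Flow equivalence of sofic shifts is decidable. Equivariant flow equivalence of finite group actions on SFTs, free or not, is decidable.
\end{corollary}

We obtain no useful bound on the running time. Both theorems are proved in Section \ref{conclusion}.

\section{From $G$-flow equivalence to admissible equivalence}\label{necessity}

We first adapt the arguments of Parry and Sullivan \cite{PS} and of Williams and Nasu (see \cite{LM,Nasu}). For finite group actions on SFTs, compare \cite{SW}.

\begin{proposition}\label{chains}
If $A,A'$ are canonical and $X_A,X_{A'}$ are $G$-flow equivalent, then a chain joins $A$ to an automaton isomorphic to $A'$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Conjugacy.} Let $\gamma$ be a generating clopen partition of a $G$-sofic shift $(X,\sigma)$, whose atoms are permuted by $G$. The $\gamma$-itineraries are paths in the graph whose vertices are the atoms and whose edges are the pairs of atoms occurring consecutively. Let $A(\gamma)$ be the canonical automaton. If $X=X_A$ and $\gamma$ is the partition by $x_0$, then $A(\gamma)$ arises from $A$ by subdividing all edges and eliminating the old vertices.

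Suppose $\gamma\le\gamma'\le\gamma\vee\sigma^{-1}\gamma$, where finer partitions are larger. Let $P_i,P_i'$ be the atoms containing $\sigma^ix$. The sequences $\cdots P_0P_0'P_1P_1'\cdots$ form a sofic shift of paths in a bipartite graph on $\gamma\sqcup\gamma'$. The pair $(P_0,P_1)$ determines $P_0'$, and $(P_0',P_1')$ determines $P_1$. So eliminating one side of its canonical automaton gives $A(\gamma)$, and eliminating the other gives $A(\gamma')$. If instead $\gamma\le\gamma'\le\gamma\vee\sigma\gamma$, use $\cdots P_0'P_0P_1'P_1\cdots$.

Given two such partitions $\gamma,\delta$, write $\gamma_n=\bigvee_{|i|\le n}\sigma^i\gamma$ and choose $n,m$ with $\delta\le\gamma_n\le\delta_m$. Joining one translate at a time, we pass by the steps above from $\gamma$ to $\gamma_n$, from $\gamma_n$ to $\delta_m$, and from $\delta$ to $\delta_m$. This proves the proposition for $G$-conjugate shifts.

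\textbf{Step 2: Flow equivalence.} In the mapping torus of $X_A$, let $C$ be the standard cross section. Let $C'$ be the pullback of the standard cross section for $X_{A'}$. Both are $G$-invariant, and so is the time coordinate $t\colon C'\to\R/\Z$.

Choose $\epsilon>0$ with $4\epsilon$ less than $1$ and less than every return time to $C'$. Choose a clopen subset of $C'$ between $t^{-1}(0)$ and $t^{-1}(-\epsilon,\epsilon)$, and move the union of its $G$-translates forward for time $2\epsilon$. This makes $C'$ disjoint from $C$ and preserves the $G$-conjugacy class of its return map.

The return map to $C\cup C'$ is now a discrete tower over each of $X_A$ and $X_{A'}$, with continuous $G$-invariant heights. By Step 1 we may recode so that the heights depend only on $x_0$. Subdivisions on each side then give canonical automata presenting the tower, and Step 1 joins them.
\end{proof}

\begin{remark}
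Step 1 shows that two canonical automata present $G$-conjugate shifts if and only if they are connected by steps $ab\mapsto ba$, with $a,b$ spans. So spans capture both relations named in \cite[Problem 2.2]{BCE}.
\end{remark}

\begin{proposition}\label{necessary}
Suppose that $\Phi_\cc(A)$ has an edge. After a move $A\to\widehat A$, the graph $\Phi_\cc(\widehat A)$ has an edge, and the induced equivalence satisfies (a) or (b) of Definition \ref{admissible}. Consequently, a chain between reduced automata determines a matching and induces an admissible equivalence.
\end{proposition}

\begin{proof}
The functor $\Phi_\cc$ takes an elimination to an elimination. It takes a cut to the cutting of a set of edges between two disjoint sets of vertices. So the two graphs have flow equivalent edge shifts. By strong connectivity, both have an edge, and one is a cycle if and only if the other is.

Each move is represented by block unitriangular matrices, so its torsion is zero. For each move, the induced equivalence or its inverse has nonnegative components. In the case of cycles, it therefore cannot send a preferred generator to the negative of one.

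Now let a chain join reduced automata $A$ and $A'$. If $v\in V$ has type $\cc$, a loop at $v$ gives an edge of $\Phi_\cc(A)$. So $\Phi_\cc(A')$ is nonempty, and $v$ is a retract of a vertex of $V'$. The same holds in the other direction. Thus the ambient structure, pulled back to $V\sqcup V'$, is a matching.

Every class of the matching meets $\T_A$. If $\cc$ is regular, there is therefore a section from a vertex of type $\cc$ to $V$, and a loop at its end lifts to an edge of $\Phi_\cc(A)$. Now apply the first statement along the chain.
\end{proof}

\section{The Factorization Theorem: setting}\label{setting}

\begin{theorem}[Factorization Theorem]\label{factorization}
Let $\T$ be a matching of reduced automata $A,A'$, and let $f\colon1-A\to1-A'$ be admissible. Then there are chains from $A$ and $A'$ to isomorphic automata, under which $f$ becomes homotopic to the map given by the isomorphism.
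\end{theorem}

Here the automata need not be canonical. When chains from $A$ and $A'$ induce $c$ and $c'$, the map $f$ ``becomes'' $c^{-1}fc'$. This is admissible by Proposition \ref{necessary}, and we keep the names $A,A',f$.

List the classes of the matching as $\cc_1,\dots,\cc_d$, so that sizes are nonincreasing and $\cc_j\preceq\cc_i$ implies $j\ge i$. Call a reduced automaton \emph{rich} if each $\cc_i$ contains the value of one of its edges. Cuts preserve richness, because a cut edge is replaced, among other edges, by its product with a loop.

\begin{lemma}\label{rich}
Each of $A,A'$ is joined by a chain to a rich automaton.
\end{lemma}

\begin{proof}
Choose one orbit of loops at each vertex orbit. Let $\ell$ be their sum, and write $A=\ell+R$. Represent each class by a path in $A$. Deleting edges of $\ell$ from its ends does not change its class. If nothing remains, the class contains a loop. So it suffices to treat finitely many paths $p$ which begin and end in $R$. Let $m$ exceed their lengths.

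Insert a copy $V^*$ of $V$, and row cut all edges from $V^*$ to $V$, $m$ times over:
\[
A\ \longrightarrow\ \mat{\ell&R\\1&0}\ \longrightarrow\ \mat{\ell&R\\ \ell^m&(1+\ell+\dots+\ell^{m-1})R}.
\]
Each $p$, followed by $m$ edges of $\ell$, now has the value of a first return path to $V$ of length at most $m$.

Subdivide all edges with both ends outside $V$, and eliminate the vertices which were outside $V$ before this subdivision. This shortens by one each first return path of length at least two. After $m$ rounds the paths in question are edges. Proposition \ref{reduce} retains these edges and the loops $\ell$.
\end{proof}

Consider the vertices of the ambient structure which are retracts of vertices of the original $V$. They include the vertices of each type $\cc_i$. By Proposition \ref{necessary}, they also include the vertices of every reduced automaton we shall reach. Every arrow between them lies in some $\cc_i$.

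In the full subcategory of $\Z\T$ on their orbits, let $\I_k$ be the ideal spanned by the basic spans of classes $\cc_k,\dots,\cc_d$. An orbit of type $\cc_j$ with $j\ge k$ is a zero object modulo $\I_k$. Our induction hypothesis is the following.

\begin{itemize}
\item[$(*_k)$] $A$ and $A'$ are rich. Their vertex orbits of types $\cc_1,\dots,\cc_{k-1}$ are identified in pairs by invertible basic spans of $\T$. Under this identification, $f$ is homotopic to $(1,1)$ modulo $\I_k$.
\end{itemize}

A homotopy modulo an ideal can be lifted. So under $(*_k)$ we may assume $f\equiv(1,1)$, and we have $A\equiv A'$, modulo $\I_k$. Lemma \ref{rich} gives $(*_1)$. Since $\I_{d+1}=0$, the statement $(*_{d+1})$ gives the theorem.

\section{The Factorization Theorem: proof}\label{factorproof}

Assume $(*_k)$ and put $\cc=\cc_k$. We arrange $(*_{k+1})$ in three cases. When $\cc$ is regular, we write $\Phi=\Phi_\cc$ and $W=W_\cc$, and fix an orbit $O=Gy$ of type $\cc$. A noninvertible arrow from $O$ to $O$ is smaller than $y$, so $\End(O)=\Z W$ modulo $\I_{k+1}$. By Section \ref{phi}, $\Phi$ vanishes on $\I_{k+1}$.

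\subsection{A regular class whose graph is a cycle}
Let $\chi\colon y\to v$ be a section with $v\in V$. By \eqref{order}, the translates of a loop at $v$ form a closed path of value $1_v$. It lifts to a closed path at $\chi$. Hence every edge of the cycle $\Phi(A)$ lies over a loop in $Gv$, and every vertex lies over $Gv$.

A path of value $\chi^*\chi$ also lifts to a closed path at $\chi$, so it consists of loops. Thus the idempotent $\chi^*\chi$ is invertible, and so is $\chi$.

It follows that $V$ has exactly one orbit of type $\cc$, and likewise $V'$. Identify both with $O$. If $\xi\in\cc$ joins vertices of $V\sqcup V'$, write $1_y=\alpha(g\xi)\beta$. Then $\alpha$ and $\alpha(g\xi)$ are sections, so both ends of $\xi$ lie in these orbits. Therefore, modulo $\I_{k+1}$, all our matrices are block diagonal with respect to $O$ and its complement, and $f=(1,1)$ on the complement.

The $O$-blocks of $A,A'$ are elements $w,w'$ of $W$. Each generates $W$, because the graphs are cycles. The $O$-blocks $u_1,u_0\in\Z W$ of $f$ satisfy
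\[
(1-w)u_0=u_1(1-w'),
\]
and both have augmentation $1$ because $f$ is oriented. Let $\Delta$ be the augmentation ideal. Reading the equation in $\Delta/\Delta^2\cong W$ gives $w=w'$. So $u_0-u_1$ is a multiple of $\sum_{x\in W}x$ with augmentation zero, and $u_0=u_1$. Finally $u_0-1\in\Delta=(1-w)\Z W$, which says that $(u_1,u_0)$ is homotopic to $(1,1)$. This proves $(*_{k+1})$.

\subsection{A null class}
We need to cut edges even when their two ends lie in the same orbit.

\begin{lemma}\label{nullcut}
Let $A$ be rich, and let $n$ be an orbit of edges in a null class. There is a chain to a rich automaton $\widehat A$ which has all the vertices of $A$, and whose other vertices have size less than $|n|$. Modulo arrows of size less than $|n|$, we have $\widehat A\equiv A-n+nA$, and the chain induces $(1-n,1)$. The same holds with $A-n+An$ and $(1,1+n)$.
\end{lemma}

\begin{proof}
Write $A=A_0+n$. Subdivide $n=ab$ through an orbit $Gu$, and row cut $b$:
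\[
A\ \longrightarrow\ \mat{A_0&a\\b&0}\ \longrightarrow\ \mat{A_0&a\\bA_0&ba}.
\]
Let $\xi=\alpha\beta$ be the value of the edge subdivided by $u$. The edges of $ba$ from $u$ have values $\beta(g\alpha)$. If one were invertible, \eqref{order} would give $\beta\chi\alpha=1_u$ for some $\chi\in\T_A$. Then $\xi\chi\xi=\xi$, contrary to nullity. So the edges of $ba$ have size less than $|u|=|n|$.

Subdivide these edges, eliminate $Gu$, and apply Proposition \ref{reduce}. The edges of $A_0$ survive. They include all the old loops, since loops lie in regular classes. The product of $n$ with a loop is also an edge, so the result is rich. All new vertices have size less than $|n|$.

Modulo arrows of size less than $|n|$, these vertices are zero objects and $ba\equiv0$. Thus $\widehat A\equiv A_0+nA_0\equiv A-n+nA$. By \eqref{elimmaps}, the induced map is
\[
\Bigl((1\ \ a)\sm{1&0\\-b&1}\sm{1\\0},\ \ (1\ \ 0)\sm{1\\bA_0}\Bigr)=(1-n,1).
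\]
For the last statement, column cut $a$ instead of row cutting $b$.
\end{proof}

Let $\cc$ be null. The ends of an arrow in $\cc$ have types earlier than $\cc$, so in $V$ or $V'$ they are among the identified vertices. Call the basic spans of class $\cc$ between these vertices \emph{places}. The parts $m,m'$ of $A,A'$ of class $\cc$ are nonzero configurations of tokens on the places. We compute modulo $\I_{k+1}$, and use $\I_k^2\subset\I_{k+1}$.

At each place $n$ there are two \emph{firings}. Each removes a token from $n$. The row firing then adds the tokens $nA$, and the column firing adds $An$. These rules depend only on $A$ modulo $\I_k$. So they are the same for $A'$, and they do not change as firings are made.

Lemma \ref{nullcut} realizes any firing at an occupied place by a chain, and creates no new places. A legal sequence with row firings totalling $x$ and column firings totalling $z$ induces $(1-x,1+z)$.

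A token can be passed from any place $\spn\xi$ to any other place $\spn{\xi'}$. Indeed, $\xi'=\alpha(g\xi)\beta$, where $\alpha,\beta$ are values of paths in $A$. Multiplying $g\xi$ by their edges one at a time keeps it in $\cc$.

Write $f\equiv(1-p,1+q)$, where $p,q$ are integer combinations of places. The equation $(1-A)f_0=f_1(1-A')$ becomes
\[
m'=m+p(A-1)+(A-1)q .
\]
Let $s$ be the sum of all places, and let $\ell$ be as in Lemma \ref{rich}. Multiplication by $\ell$ on either side permutes the places. Hence $s(A-1)\ge0$ and $(A-1)s\ge0$.

For $T$ large, consider the firing totals $(p+Ts,\,q+Ts)$ starting from $m$, and $(Ts,Ts)$ starting from $m'$. Formally, both lead to the nonnegative configuration
\[
m'+Ts(A-1)+T(A-1)s .
\]
By Lemma \ref{tokens}, both can be carried out legally. After the corresponding chains, $f$ becomes
\[
(1+p+Ts,\ 1-q-Ts)\,(1-p,\ 1+q)\,(1-Ts,\ 1+Ts)\equiv(1,1).
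\]
This proves $(*_{k+1})$.

\subsection{A regular class whose graph is not a cycle}
Let $\J\subset\I_k$ be the ideal spanned by the $\spn\xi$ with $\xi\preceq1_y$; these are the arrows which factor through a vertex of $O$. For a sum $V$ of orbits, let $\El_\cc(V)$ be the group generated by the matrices $1+n$, where $n$ is a basic span between two different summands, at least one of which has type $\cc$. We use three lemmas.

\begin{lemma}\label{elementary}
There are $r,r'\ge2$ such that $V\oplus O^r$ and $V'\oplus O^{r'}$ have equally many orbits of type $\cc$, and such that, when these are identified, $f$ is represented modulo $\I_{k+1}$ by an isomorphism with both components in $\El_\cc(V\oplus O^r)$.
\end{lemma}

\begin{proof}
Work modulo $\I_{k+1}$, and stabilize by copies of $O$ so that $V=V'$. Up to translation, an arrow of class $\cc$ is a product $\alpha\beta$ through $y$. Both factors have size $|y|$ and hence group $G_y$, so $\spn{\alpha\beta}=\spn\alpha\spn\beta$. Thus every matrix in $\I_k$ factors through a sum of copies of $O$.

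In particular $f_0=1+ab$ with such a factorization. Apply Lemma \ref{represent} to
\[
\Psi=\mat{1+ab&a\\b&1}=\mat{1&a\\0&1}\mat{1&0\\b&1}.
\]
It gives a representative $F$ with $F_0\in\El_\cc$ and $F_1\equiv1$ modulo $\I_k$. Write $F_1=1+a'b'$ through $O^t$. By \eqref{rotate},
\[
F_1\oplus1=E\bigl(1\oplus(1+b'a')\bigr)E'
\]
with $E,E'\in\El_\cc$ and $1+b'a'\in\GL_t(\Z W)$.

The images under $\Phi$ of elements of $\El_\cc$ vanish in $K_1$. Proposition \ref{retraction} therefore gives $[1+b'a']=-\tau_\cc(f)=0$ in $K_1(\Z W)$. So $1+b'a'$ is stably a product of elementary matrices, and a further stabilization puts $F_1$ in $\El_\cc$.
\end{proof}

Call a rich automaton \emph{large} if every basic span of $\J$ between its vertex orbits occurs in it with coefficient at least $4$.

\begin{lemma}\label{enlarge}
For every $r\ge2$ there is a chain from $A$ to a large automaton $\widehat A$ on $V\oplus O^r$. Its equivalence is represented by an isomorphism $(1-A)\oplus1\to1-\widehat A$ with both components in $\El_\cc(V\oplus O^r)$.
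\end{lemma}

\begin{proof}
We will only insert orbits of type $\cc$, and only cut edges with an end of type $\cc$. This ensures the last statement.

\textbf{Step 1: Two loops.} Suppose that $u$ has type $\cc$, and that all vertices outside $Gu$ have loops. The first return paths from a vertex of $\Phi(Gu)$ to $\Phi(Gu)$ correspond to the first return paths from $u$ to $Gu$ with invertible value. Since $\Phi(A)$ is strongly connected, has an edge and is not a cycle, there are at least two. Repeatedly row cutting all edges which leave $Gu$ turns two of them into loops at $u$. These lie in different $G$-orbits, since $G_u$ fixes each.

\textbf{Step 2: New orbits.} If there is no vertex of type $\cc$, subdivide an orbit of edges of class $\cc$. Such edges exist by richness, and they are not loops. Otherwise, give an orbit of type $\cc$ two orbits of loops, and subdivide one of those.

In either case the subdivided value $\xi=\alpha\beta$ satisfies $\xi\chi\xi=\xi$ for some $\chi$. It follows that $\beta\chi\alpha=1_u$ at the new vertex $u$, so $u$ has type $\cc$. Give $u$ two loops by Step 1. The automaton is again rich. Do this $r$ times. Let $Gu$ be the last orbit added, and $Gu'$ another of the new orbits.

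\textbf{Step 3: Duplicating edges.} Let $w_1,w_2$ be two orbits of loops at $Gu$, and let $n$ be an orbit of edges leaving $Gu$. A column cut replaces $n$ by a span containing $w_1n+w_2n$. For $i=1,2$, column cut $w_in,w_i^2n,\dots$ until $n$ reappears. We have gained a copy of $n$, and no coefficient has decreased. Edges entering $Gu$ are duplicated in the same way by row cuts. By duplicating first, we can now cut any edge between $Gu$ and another orbit, as often as we like, without decreasing any coefficient.

\textbf{Step 4: Filling $\J$.} An arrow from $Gu$ to another orbit is the value of a path. Break this path at its visits to $Gu$. Row cuts turn each piece into an edge. Column cuts then attach the earlier pieces, one by one, to the last. So the arrow becomes the value of an edge. Arrows into $Gu$ from other orbits are treated symmetrically.

An arrow of $\J$ with neither end in $Gu$ factors through $Gu$. One with both ends in $Gu$ factors through the isomorphic orbit $Gu'$. In both cases the two factors are now values of edges, and a row cut produces their product. Repetition makes all these coefficients at least $4$.
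\end{proof}

For the third lemma, let $A$ be large and put $B=A-1$. Changing the signs of two matrices does not change the maps or the homotopy classes between them. For $N\colon V\to V$, $P\colon V\to O$ and $Q\colon O\to V$, put
\[
[N;P,Q]=\mat{N+PQ&P\\Q&1}=\mat{1&P\\0&1}\mat{N&0\\0&1}\mat{1&0\\Q&1}.
\]
The factorization gives an equivalence
\[
\pi=\Bigl(\sm{1\\0},\sm{1\\-Q}\Bigr)\colon[N;P,Q]\to N .
\]
Call the triple \emph{ample} if $N\equiv B$ modulo $\J$, and every basic span of $\J$ with the appropriate ends has positive coefficient in $P$, in $Q$ and in $N+PQ$. Then $1+[N;P,Q]$ is a rich automaton on $V\oplus O$, since its coefficients outside $\J$ are those of $A$.

Every $N\equiv B$ modulo $\J$ gives an ample triple once all coefficients of $P$ and $Q$ are large enough. This is because every arrow of $\J$ factors through $O$. The use of a unit entry as a pivot is in the spirit of Franks \cite{Franks}.

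\begin{lemma}\label{pivot}
Let $A$ be large, with distinct vertex orbits $Z,Z'$ of type $\cc$. Let $D$ be the diagonal matrix equal to $-1$ on $Z$ and to $1$ elsewhere. Suppose $U,U'\in\El_\cc(V)$, $N=UDBU'$, and $(N,P,Q)$ is ample. Then there is a chain from $A$ to $1+[N;P,Q]$ whose equivalence, followed by $\pi$, is $(DU^{-1},U')\colon B\to N$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Changing $P$ and $Q$.} For an ample triple, adding a basic span $n$ to $P$ is the row cut of a copy of $n$ in $P$. Adding one to $Q$ is a column cut. These cuts preserve ampleness and commute with $\pi$. Two ample triples with the same $N$ have a common upper bound. So they are joined by a chain which commutes with $\pi$.

\textbf{Step 2: Changing $N$.} Let $E=1+n$ be a generator of $\El_\cc(V)$. Then $n\in\J$, so $n$ occurs in $N+PQ$. Its row and column cuts are
\begin{equation}\label{changeN}
[N;P,Q]\to[EN;EP,Q],\qquad [N;P,Q]\to[NE;P,QE].
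\end{equation}
Under $\pi$ they correspond to $(E^{-1},1)$ and $(1,E)$. All these triples are ample when $P,Q$ are large. With Step 1 and the inverse moves, we can thus multiply $N$ on either side by any element of $\El_\cc(V)$. It remains to prove the lemma for one choice of $U,U',P,Q$.

\textbf{Step 3: A first ample triple.} Let $c\colon O\to Z$ be an invertible basic span, and put $a=2c^{-1}$, regarded as a span $V\to O$. Then $ca=2$ and $1-ac=D$. Since $A$ is large, we can insert $O$ using the spans $a,c$, and then row cut $c$:
\[
B\ \longrightarrow\ \mat{B-ac&a\\c&-1}\ \longrightarrow\ \mat{B-ac&a\\c(B-1)&1}=[DB;\,a,\,c(B-1)].
\]
Here each displayed matrix is the automaton minus $1$. By \eqref{elimmaps}, the induced equivalence followed by $\pi$ is $(1-ac,1)=(D,1)$.

Both $B-ac$ and $c(B-1)$ are positive on $\J$. Row cut one copy of each basic span from another orbit of $V$ to $Z$, and then one invertible basic span from $Z$ to $Z'$. The rows of the matrix at $Z$ and $Z'$ are nonnegative, so no coefficient decreases. The first cuts make $P$ positive outside row $Z$, and the last makes it positive in row $Z$. By \eqref{changeN}, we reach an ample triple with $N=UDB$ for some $U\in\El_\cc(V)$, and with the required equivalence.
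\end{proof}

We can now finish. Take $r,r'$ from Lemma \ref{elementary}, and apply Lemma \ref{enlarge} to $A$ and $A'$. Both automata are then large. Modulo $\I_{k+1}$ their vertex sets are identified, and $f$ is homotopic to an isomorphism $(F_1,F_0)\colon B\to B'$ with $F_1,F_0\in\El_\cc(V)$.

Use corresponding orbits $Z$ on the two sides. The matrix $D$ normalizes $\El_\cc(V)$. Apply Lemma \ref{pivot} to $A$ with $U=DF_1^{-1}D$ and $U'=F_0$, and to $A'$ with $U=U'=1$. The resulting matrices satisfy
\[
N=DF_1^{-1}BF_0\equiv DB'=N' \pmod{\I_{k+1}}.
\]
On both sides, take every coefficient of $P$ and $Q$ equal to the same large integer. The two new automata then agree modulo $\I_{k+1}$, and so do their maps $\pi$.

Followed by $\pi$, the first chain gives $(F_1D,F_0)$, and the second gives $(D,1)$. Since $(F_1D,F_0)=(F_1,F_0)(D,1)$, the map $f$ has become homotopic to $(1,1)$ modulo $\I_{k+1}$. This proves $(*_{k+1})$ in the last case, and with it Theorem \ref{factorization}. \qed

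\section{Conclusion of proofs}\label{conclusion}

\begin{proof}[Proof of Theorem \ref{classification}]
Propositions \ref{chains} and \ref{necessary} give $(1)\Rightarrow(2)$. Theorem \ref{factorization} and Lemma \ref{moves} give $(2)\Rightarrow(1)$.

A pair of units satisfying the equation in (3) represents an equivalence $f\colon1-A\to1-A'$, with $\tau_\cc(f)=\kappa_\cc(U_0)-\kappa_\cc(U_1)$. By Lemma \ref{represent}, every equivalence arises in this way. So $(2)\Leftrightarrow(3)$.
\end{proof}

For decidability we use three published results. The first was applied to flow equivalence of SFTs in \cite{BSt}.

\begin{enumerate}
\item[(i)] \cite[Algorithms A and B]{GS} Let $H\le\GL_n(\mathbb C)$ be an algebraic group given by explicit equations over $\Q$, and put $H_\Z=H\cap\GL_n(\Z)$. One can compute a finite generating set of $H_\Z$. Given an explicit rational action of $H$ defined over $\Q$, and two rational vectors, one can decide whether an element of $H_\Z$ takes one to the other, and find such an element.
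\item[(ii)] \cite{BCNS} Given an order in a finite-dimensional simple $\Q$-algebra, one can compute a finite presentation of its unit group, with explicit units as generators.
\item[(iii)] \cite{Bass,Vas} For a finite group $W$, the ring $\Z W$ has stable rank at most $2$. Consequently, for $n\ge4$, the map $\GL_n(\Z W)\to K_1(\Z W)$ is onto, and its kernel is the elementary subgroup.
\end{enumerate}

\begin{lemma}\label{computeK}
Given a finite group $W$, one can compute a finite presentation of the abelian group $K_1(\Z W)$, and the class in it of any given invertible matrix.
\end{lemma}

\begin{proof}
The order $M_4(\Z W)$ has finite index in the product of its projections to the simple factors of $M_4(\Q W)$. So $\GL_4(\Z W)$ has finite index in the product of their unit groups, and membership in it is decidable. By (ii) and the Reidemeister--Schreier process, we obtain a finite presentation of $\GL_4(\Z W)$.

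The elementary subgroup is perfect, so by (iii) the abelianization of $\GL_4(\Z W)$ is $K_1(\Z W)$. To find the class of $u$, enumerate products of stabilized generators, their inverses and elementary matrices until a stabilization of $u$ appears.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decidable}]
Recode so that $G$ permutes the symbols. The follower sets are computable from a labeled graph. Indeed, the set of end vertices of paths labeled by a left-infinite ray is the range of a relation $\varepsilon\mu$, where $\varepsilon,\mu$ lie in the finite transition semigroup and $\varepsilon$ is idempotent. Every nonempty such range occurs, and comparing their follower sets amounts to comparing regular languages. With Proposition \ref{reduce}, we thus compute reduced canonical automata $A,A'$.

We test Theorem \ref{classification}(3) for each of the finitely many matchings. Compute $\Lambda$, the regular classes, the groups $W_\cc$ and the functors $\Phi_\cc$. Discard the matching unless $\Phi_\cc(A)$ and $\Phi_\cc(A')$ are cycles for the same classes. Put $M=(1-A)\oplus1$ and $M'=1\oplus(1-A')$.

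Through the regular representation on a $\Z$-basis of $\Lambda$, the group
\[
H=(\Lambda\otimes\mathbb C)^\times\times(\Lambda\otimes\mathbb C)^\times
\]
is an algebraic group given by linear equations over $\Q$, and $H_\Z=\Lambda^\times\times\Lambda^\times$. It acts on $\Lambda\otimes\mathbb C$ by $x\mapsto U_1xU_0^{-1}$. By (i), we decide whether there is an isomorphism $U\colon M\to M'$, and find one if so. The stabilizer of $M$ is cut out by the linear equations $MU_0=U_1M$. So (i) also gives generators of $\Aut(M)$.

To an isomorphism $M\to M$ or $M\to M'$, assign the following data. For each regular class whose graphs are not cycles, take $\kappa_\cc(U_0)-\kappa_\cc(U_1)$. For each of the other regular classes, take the two signs by which the isomorphism acts on the preferred generators, regarded as elements of $\Z/2$. This defines a map $\omega$ to a finite product of groups $K_1(\Z W_\cc)$ and $\Z/2$. It is additive under composition. It is computable by Proposition \ref{retraction} and Lemma \ref{computeK}.

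The isomorphisms $M\to M'$ form the set $\Aut(M)\,U$, and condition (3) asks for one with $\omega=0$. Such an isomorphism exists exactly when $\omega(U)\in\omega(\Aut(M))$. This is a subgroup membership problem in a finitely presented abelian group, and is therefore decidable.
\end{proof}

\appendix

\section{$K_1$ of the Burnside category}\label{kappendix}

Proposition \ref{retraction} is a relative of the splitting of equivariant Whitehead groups by orbit type (see \cite{Luck}). We give a direct proof, since we need an effective one.

\begin{proof}[Proof of Proposition \ref{retraction}]
Let $\Bur^m\subset\Bur_W$ be the full subcategory of $W$-sets whose stabilizers have order at most $m$. Then $\Bur^1$ consists of the free $W$-sets, and $\Bur^{|W|}=\Bur_W$. It suffices to construct a left inverse to $K_1(\Bur^{m-1})\to K_1(\Bur^m)$.

Fix $V$ in $\Bur^m$. Let $\mathfrak a\subset\End(V)$ be the ideal spanned by the transitive spans with stabilizers of order less than $m$. A span $V\leftarrow E\to V$ in $\mathfrak a$ has the \emph{standard factorization} $(V\leftarrow E=E)(E=E\to V)$ through the object $E$ of $\Bur^{m-1}$.

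Consider all pairs of matrices $a\colon V\to Q$, $b\colon Q\to V$ with $Q$ in $\Bur^{m-1}$, modulo the relations $(ac,b)\sim(a,cb)$. Under direct sum, $(a,b)+(a,b')\sim(a,b+b')$, and likewise in the first variable. So the classes form an abelian group, generated by pairs of actual spans.

Take such a pair $V\leftarrow E\to Q$, $Q\leftarrow E'\to V$. Split off the factors $V\leftarrow E=E$ and $E'=E'\to V$. The part between them is the span $E\leftarrow E\times_QE'\to E'$, which factors through $E\times_QE'$. Hence the pair is equivalent to the standard factorization of its product. Thus standard factorization defines a surjective homomorphism from $\mathfrak a$ to the group of classes. It has the left inverse $(a,b)\mapsto ab$, so the class of $(a,b)$ is determined by $ab$.

For a unit $1+ab\in1+\mathfrak a$, put $\lambda(1+ab)=[1+ba]\in K_1(\Bur^{m-1})$. This is well defined, since \eqref{rotate} gives $[1+bac]=[1+cba]$. It is invariant under conjugation by $\Aut(V)$. It is also a homomorphism. Indeed, $(1+ab)(1+a'b')-1$ is the product of the row $(a\ \ (1+ab)a')$ and the column with entries $b,b'$. Multiplying these in the other order and adding $1$ gives
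\[
\mat{1+ba&0\\b'a&1+b'a'}\mat{1&ba'\\0&1}.
\]

The transitive spans outside $\mathfrak a$ are isomorphisms between orbits with stabilizers of order $m$. Their linear span is closed under multiplication. For $u\in\Aut(V)$, let $s(u)$ be the part of $u$ in this span, plus the identity on the other orbits. Then $s$ is an endomorphism of the group $\Aut(V)$, and $s(u)^{-1}u\in1+\mathfrak a$.

By conjugation invariance, $u\mapsto\lambda(s(u)^{-1}u)$ is a homomorphism. It is compatible with stabilization and with isomorphisms of $W$-sets, so it defines a map on $K_1(\Bur^m)$. If $V$ lies in $\Bur^{m-1}$, then $s(u)=1$ and $\lambda(u)=[u]$. This is the required left inverse, and each step in its construction is effective.
\end{proof}

\section{Firing sequences}

The following lemma is a special case of the reachability criterion for communication-free Petri nets; see Esparza \cite{Esparza}. We include a proof.

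There are finitely many places and finitely many firings. A firing removes one token from a specified place, and then adds a specified nonnegative configuration. It is \emph{legal} if that place is occupied. Draw an edge from $p$ to $p'$ if some firing at $p$ adds a token at $p'$.

\begin{lemma}\label{tokens}
Suppose that this graph is strongly connected, and let $m$ be a nonzero configuration. There is an integer $T$ with the following property. If each firing is prescribed a multiplicity at least $T$, and the formal result of applying them all to $m$ is nonnegative, then they can be ordered into a legal sequence.
\end{lemma}

\begin{proof}
By following one token through the graph, we find a legal sequence during which every place is occupied at some time. Let $T$ be its length. Among the legal sequences with this property which do not exceed the prescribed multiplicities, choose a longest.

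Suppose that some firings remain, and let $S$ be the set of their places. By maximality, every place in $S$ is empty at the end of the sequence. Since the formal result is nonnegative, every place in $S$ receives a token from a remaining firing. Tracing backwards, we find remaining firings at distinct places $p_1,\dots,p_j$, each adding a token at the next place in cyclic order.

Insert these firings in cyclic order, starting at a moment when $p_1$ is occupied. They are legal, and together they decrease no coordinate. So the rest of the sequence stays legal, and every place is still occupied at some time. This contradicts maximality.
\end{proof}

\end{document}
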